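\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbf R}
\let\pa=\partial
\let\ve=\varepsilon
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Prandtl equation with reverse flow]{Steady Prandtl solutions with reverse flow for general data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using invariant sets in Crocco and von Mises variables, we prove that the steady Prandtl equation with a region of reverse flow has a unique solution on a short plate, for arbitrary smooth nondegenerate inflow profiles and an arbitrary pressure. No background flow and no smallness of the data are assumed. The restriction on the length cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the steady Prandtl equation downstream of separation:
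\begin{equation}\label{P}
\left\{\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u+p'(x)=0\quad\text{in }\Omega,\\
&\pa_xu+\pa_yv=0\quad\text{in }\Omega,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u(x,y)=U(x),
\end{aligned}\right.
\end{equation}
where $\Omega=(0,L)\times(0,+\infty)$. The outer flow $U$ is smooth and positive on $[0,+\infty)$, and $UU'+p'=0$.

As long as $u>0$, \eqref{P} is an evolution equation in $x$. Oleinik \cite[Theorem 2.1.1]{OS} solved it for general positive data, on a short interval for any pressure and on every interval if $p'\le0$. Behind a separation point the fluid next to the wall moves upstream. The equation is then forward parabolic above an unknown curve $\{u=0\}$ and backward parabolic below it, so data must be given at both ends of the plate. Stewartson \cite{St} found self-similar flows of this kind. The existence theorems of Iyer and Masmoudi \cite{IM} and of Dalibard, Marbach and Rax \cite{DMR} treat small perturbations of a reversed flow that is already known. To our knowledge, it has been open whether Oleinik's theorem for general data has a counterpart with reverse flow. We prove that it does.

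Near $\{u=0\}$ we use the Crocco variables $\xi=x$, $\eta=u$, $w=\pa_yu$. For $\eta_-<0<\eta_+$ let
\begin{gather*}
D=(0,L)\times(\eta_-,\eta_+),\qquad \Sigma=\big(\{0\}\times(0,\eta_+)\big)\cup\big(\{L\}\times(\eta_-,0)\big),\\
\Gamma=\Sigma\cup\big([0,L]\times\{\eta_-,\eta_+\}\big).
\end{gather*}
Between the level curves $u=\eta_\pm$, the problem reads
\begin{equation}\label{C}
\eta\pa_\xi w-p'\pa_\eta w-w^2\pa_\eta^2w=0\quad\text{in }D,\qquad w=w_\Gamma\quad\text{on }\Gamma.
\end{equation}
A \textit{solution} of \eqref{C} lies between two positive constants, is continuous on $\overline D\setminus\{(0,0),(L,0)\}$, and has continuous derivatives $\pa_\xi w,\pa_\eta w,\pa_\eta^2w$ in $D$. Our starting point is that \eqref{C} can be solved inside an invariant set, for data of any size and for any length.

\begin{theorem}\label{T1}
Let $L>0$, and let $w_\Gamma$ be Lipschitz with $K^{-1}\le w_\Gamma\le K$. Then \eqref{C} has exactly one solution. It is smooth in $D$ and
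\begin{equation}\label{inv1}
K^{-1}\le w\le K\quad\text{in }D.
\end{equation}
If $\tilde w$ is the solution for a second such datum, then
\begin{equation}\label{L1}
\|w-\tilde w\|_{L^1(D)}\le C\|w_\Gamma-\tilde w_\Gamma\|_{L^1(\Gamma)},
\end{equation}
where $C$ depends only on $K$, $\eta_\pm$ and a bound for $|p'|$ on $[0,L]$.
\end{theorem}

\subsection{Main Result}
We prescribe the profile $u_0$ of the fluid that enters at $x=0$ and the profile $u_1$ of the fluid that enters at $x=L$. Let $H>0$. We assume that $u_0\in C^\infty([0,+\infty))$ has bounded derivatives, that $u_1\in C^\infty([0,H])$, and that
\begin{equation}\label{data}
\begin{aligned}
&u_0>0\text{ in }(0,+\infty),\quad u_0(0)=0,\quad u_0'(0)>0,\quad u_0(+\infty)=U(0),\\
&u_1<0\text{ in }(0,H),\quad u_1(0)=u_1(H)=0,\quad u_1'(0)<0<u_1'(H).
\end{aligned}
\end{equation}
A \textit{reversed solution} with these data is a pair $(u,v)$, together with a positive function $\Lambda\in C([0,L])$, with the following properties.
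\begin{itemize}
\item[(S1)] $u$ is bounded and continuous in $\overline\Omega$, negative for $0<y<\Lambda(x)$ and positive for $y>\Lambda(x)$. Moreover $\Lambda(L)=H$ and
\[
u(0,\Lambda(0)+y)=u_0(y)\quad(y\ge0),\qquad u(L,y)=u_1(y)\quad(0\le y\le H).
\]
\item[(S2)] $\pa_yu$ is bounded, is continuous in $\overline\Omega\setminus\{(0,\Lambda(0)),(L,H)\}$, and is negative on $y=0$. As $y\to+\infty$, $u\to U$ and $\pa_yu\to0$ uniformly in $x$.
\item[(S3)] $\pa_xu,\pa_x\pa_yu,\pa_y^2u,\pa_y^3u$ are continuous in $\Omega$, $v$ is continuous in $(0,L)\times[0,+\infty)$, and \eqref{P} holds pointwise.
\end{itemize}

\begin{theorem}\label{T2}
Let $u_0$ and $u_1$ satisfy \eqref{data}.

(i) Existence and uniqueness: There is $L_0>0$, depending only on $u_0$, $u_1$ and $U$, such that for every $L\in(0,L_0]$ there is exactly one reversed solution. For this solution $\Lambda\in C^1((0,L))$, $\pa_yu$ has a positive lower bound on the curve $y=\Lambda(x)$, and $u(x,\Lambda(x)+y)$ is smooth for $0<x<L$, $y>-\Lambda(x)$.

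(ii) Nonexistence on long plates: Let $U\equiv1$. There is $L_1<+\infty$, depending only on $u_0$ and $u_1$, such that no reversed solution exists for $L>L_1$.
\end{theorem}

The profiles need not be monotone, and they satisfy no compatibility or orthogonality condition. The slopes $u_0'(0)$ and $u_1'(H)$ are unrelated, so the vorticity near $\{u=0\}$ may vary by any amount, however small $L$ is. Uniqueness holds among all reversed solutions, with no bound assumed on their norms. In particular, the height $\Lambda(0)$ is determined by the data and cannot be prescribed as well.

Part (ii) shows that Oleinik's global theorem for $p'\le0$ has no analogue in this class. We always have $\Lambda>0$: the passage through the separation point itself is not treated.

\subsection{Methodology of Proof}
We take the main idea from Guo, Wang and Zhang \cite{GWZ}, who proved dynamic stability of attached monotone layers. In place of spectral information they use pointwise inequalities that the Crocco equation preserves. A tangential derivative of the solution satisfies the linearized equation, the equation expresses the potential of that linearization through such derivatives, and a concave weight absorbs the part of the potential with the wrong sign. Estimates of this kind need no reference flow, which is what general data require.

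We use the idea twice. Near $\{u=0\}$, the bounds \eqref{inv1} allow one concave weight $\chi(\eta)$ to dominate the pressure term. The weight is applied to the equation for $|1/w-1/\tilde w|$ and gives \eqref{L1}. This estimate involves no derivative of $w$. It is therefore unaffected by the singularities at $(0,0)$ and $(L,0)$, which in \cite{DMR} force orthogonality conditions for higher regularity.

The profile cannot be monotone all the way to the wall, so away from $\{u=0\}$ we use the von Mises unknown $W=u^2$. Let $s$ be the distance to the wall measured by the stream function. With $x$ running in the direction of the flow and $P$ the pressure gradient in that direction, $z=\pa_xW$ solves
\begin{equation}\label{zeq}
\pa_xz=\sqrt W\,\pa_s^2z+\frac{z+2P}{2W}\,z-2P'.
\end{equation}
The potential depends on $z$ and is singular at the wall. Concave weights close the invariant set
\begin{equation}\label{inv2}
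C^{-1}s\le W\le Cs,\qquad |\pa_xW|\le C,\qquad x|\pa_xW|\le Cs.
\end{equation}

The regions are joined by Schwarz's alternating method. The Crocco solution supplies the velocity on two streamlines, and the von Mises solutions return the vorticity on two level curves of $u$. Since the constant in \eqref{L1} is independent of $L$, this map has Lipschitz constant $O(L)$.

For uniqueness we show that every reversed solution is a fixed point of this map. An upper bound for the vorticity prevents the curve $\{u=0\}$ from sweeping across the incoming streamlines, and this forces the solution into \eqref{inv1}.

\subsection{Existing Literature}
For attached flows we refer to \cite{OS}. The singularity at separation predicted by Goldstein \cite{Go} was established by Dalibard and Masmoudi \cite{DM}; see also \cite{SWZ,DGIM}. Equation \eqref{zeq} appears in \cite{SWZ}.

Reversed Falkner--Skan profiles were studied rigorously by Hastings \cite{Ha}, and Klemp and Acrivos \cite{KA} integrated the equations numerically through a region of reverse flow. For the linear forward-backward theory see \cite{BG,Pa}. Kuznetsov \cite{Ku} proved $L^1$ stability of entropy solutions of the model $u\pa_xu=\pa_y^2u$.

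The closest works are \cite{IM} and \cite{DMR}. Iyer and Masmoudi solve the problem on the half-line for a class of data near the reversed Falkner--Skan flows. For those data they reach lengths of order one, which Theorem \ref{T2} does not. The decomposition into a Crocco region and two overlapping von Mises regions is theirs. Dalibard, Marbach and Rax take $u$ as an independent variable and solve the problem between two level curves close to $\{u=0\}$, for small perturbations of a given flow. They prescribe the zero of $u$ at both ends, and they need one condition on the data for bounded vorticity and three for higher regularity. Theorem \ref{T1} removes the smallness and the reference flow from the vorticity formulation of their problem.

The conservative equation for $1/w$ and its $L^1$ theory were used by Xin, Zhang and Zhao \cite{XZ,XZZ} for unsteady attached flows. Regularity in that setting is studied in \cite{XZZ,JLY}. The barrier argument in Lemma \ref{L42} is of the kind used for free boundaries with a prescribed gradient, as in \cite{CV}.

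\section{Preliminaries}
Write $P=p'$, and let $\psi$ be a stream function, so that $\pa_y\psi=u$ and $\pa_x\psi=-v$. Where $u>0$, the function $W(x,\psi)=u^2$ satisfies $\pa_\psi W=2\pa_yu$, $\sqrt W\pa_\psi^2W=2\pa_y^2u$ and
\begin{equation}\label{VM}
\pa_xW=\sqrt W\,\pa_\psi^2W-2P.
\end{equation}
Where $\pa_yu>0$, put $f=1/w$. The Crocco equation becomes
\begin{equation}\label{feq}
\eta\pa_\xi f-P\pa_\eta f+\pa_\eta^2w=0,
\end{equation}
and $y,\psi$, as functions of $(\xi,\eta)$, satisfy
\begin{equation}\label{rec}
\pa_\eta y=f,\qquad\pa_\eta\psi=\eta f,\qquad\pa_\xi\psi=Pf-\pa_\eta w.
\end{equation}
Conversely, a solution of \eqref{VM} or \eqref{feq} produces a solution of the differential equations in \eqref{P}, through $\pa_\psi y=W^{-1/2}$ or \eqref{rec}. Here \eqref{feq} is the integrability condition for $\psi$. In this reconstruction we may add any $C^1$ function of $x$ to $y$, and any constant to $\psi$. The rotation
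\begin{equation}\label{rot}
(x,y,u,v)\mapsto(L-x,-y,-u,-v),\qquad P(x)\mapsto-P(L-x),
\end{equation}
preserves the equations, $\psi$ and $\pa_yu$. It turns the reversed region into a forward one.

Equation \eqref{VM} can be written as $\pa_x\sqrt W=\frac12\pa_\psi^2W-P/\sqrt W$. Thus \eqref{VM}, and \eqref{feq} for $\eta\ge c>0$, are uniformly parabolic equations in divergence form as long as the solution lies between two positive constants. For such solutions we use the following classical facts \cite[Chapters III--V]{LSU}. Their constants depend on these two bounds, on the intervals, and on bounds for the data and the derivatives of $P$. They are uniform for $L\in(0,1]$.
\begin{itemize}
\item[(A)] A weak solution on $(0,L)\times I$ is smooth in the interior. It is continuous up to the final time and up to any part of the parabolic boundary where its data are Lipschitz. If its initial value is smooth, then all its derivatives are bounded on $[0,L]\times I'$ for $I'\Subset I$.
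\item[(B)] Two solutions $Z,\tilde Z$ with the same smooth initial value satisfy
\[
\|Z-\tilde Z\|_{C^1([0,L]\times I')}\le C\|Z-\tilde Z\|_{L^1((0,L)\times I)}.
\]
This is the interior estimate for the linear equation of $Z-\tilde Z$, extended by zero to negative times.
\item[(C)] Consider the Dirichlet problem for \eqref{VM} on a bounded interval, with a smooth initial value and $C^2$ lateral values that are compatible to first order at the corners. Given positive upper and lower a priori bounds, it has a solution with $\pa_xW$ and $\pa_\psi^2W$ continuous on the closed rectangle. Near each lateral side, these derivatives are bounded in terms of the data and the a priori bounds near that side.
\end{itemize}

On the line $\eta=0$ we need two further results.
\begin{itemize}
\item[(D)] A bounded weak solution of $\eta\pa_\xi f=\pa_\eta(a\pa_\eta f)+b\pa_\eta f$ with $\pa_\eta f\in L^2$ is locally H\"older continuous, if $a>0$ and $a,1/a,b$ are bounded and measurable. This is the time-independent case of the H\"older estimate in \cite{GIMV}.
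\item[(E)] The Airy operators $-\pa_\eta^2\pm i\eta$ are isomorphisms from $\{\phi\in H^2(\R):\eta\phi\in L^2(\R)\}$ onto $L^2(\R)$; see \cite[Chapter 14]{He}.
\end{itemize}

\begin{lemma}\label{L21}
Let $f=1/w$ lie between two positive constants, with $\pa_\eta f\in L^2(D)$, and let \eqref{feq} hold in the sense of distributions. Then $w\in C^\infty(D)$.
\end{lemma}

\begin{proof}
By (D), $f$ and $w$ are $C^\alpha$ near a given point of $D$, for some $\alpha\in(0,\frac13]$. Let $a_0$ be the value of $w^2$ at this point. Write $\Delta\phi=\phi(\xi+h,\eta)-\phi(\xi,\eta)$ for small $h>0$. Norms and $O$-terms are taken in $L^2$.

\textit{Step 1. A linear estimate.} Suppose that $\phi,F_j\in L^2(\R^2)$ have compact support and
\[
(\eta\pa_\xi-a_0\pa_\eta^2)\phi=\pa_\eta^2F_2+\pa_\eta F_1+F_0.
\]
Take the Fourier transform in $\xi$, with frequency $k\neq0$. By (E) and scaling, the solution of $(-ik\eta-a_0\pa_\eta^2)\theta=\hat\phi(k,\cdot)$ satisfies $\|\pa_\eta^j\theta\|\le C_0|k|^{(j-2)/3}\|\hat\phi\|$ for $j=0,1,2$, with $C_0=C_0(a_0)$. Testing with $\theta$ gives $\|\hat\phi\|\le C_0\sum_j|k|^{(j-2)/3}\|\hat F_j\|$. Since $|e^{ikh}-1|\le2|kh|^\nu$ for $0\le\nu\le1$, we obtain, for every $N\ge1$,
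\begin{equation}\label{lin}
\|\Delta^N\phi\|\le C_0\|\Delta^NF_2\|+2C_0h^{1/3}\big(\|\Delta^{N-1}F_1\|+\|\Delta^{N-1}F_0\|\big).
\end{equation}
Choose a ball $B$ around the point such that $C_0|a_0-w(X)w(X')|\le\frac12$ for $X,X'\in B$. For $\zeta\in C_c^\infty(B)$, \eqref{feq} shows that \eqref{lin} applies to $\phi=\zeta f$, with
\[
F_2=-\zeta(w+a_0f),\quad F_1=P\zeta f+2w\pa_\eta\zeta,\quad F_0=(\eta\pa_\xi\zeta-P\pa_\eta\zeta)f-w\pa_\eta^2\zeta.
\]

\textit{Step 2. Regularity in $\xi$.} We claim that for each $\sigma\ge0$ there is $n$ such that $\Delta^nf$ and $\Delta^nw$ are $O(h^\sigma)$ on compact subsets of $B$. This is clear for $\sigma=0$. Assume it for $\sigma$. It persists when $n$ increases, so we take $n\ge\sigma+1$ and put $N=2n$. The formula
\[
\Delta^N(\phi_1\phi_2)=\sum_{j=0}^N\binom Nj\Delta^j\phi_1\cdot(\Delta^{N-j}\phi_2)(\xi+jh,\eta)
\]
gives $\Delta^N(\zeta f)=\zeta\Delta^Nf+O(h^{\sigma+1})$, the same relation for $w$, and $\Delta^{N-1}F_j=O(h^\sigma)$ for $j=0,1$.

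Now apply the formula to $fw=1$. In each term with $0<j<N$, one factor is a difference of order at least $n$, and the other is bounded pointwise by $Ch^\alpha$. Hence
\begin{equation}\label{dw}
\Delta^Nw=-w(\xi,\eta)\,w(\xi+Nh,\eta)\,\Delta^Nf+O(h^{\sigma+\alpha}).
\end{equation}
Therefore \eqref{lin} yields $\|\zeta\Delta^Nf\|\le\frac12\|\zeta\Delta^Nf\|+O(h^{\sigma+\alpha})$. Together with \eqref{dw}, this proves the claim for $\sigma+\alpha$, and so for all $\sigma$. By Plancherel's theorem, all $\pa_\xi^kf$ and $\pa_\xi^kw$ belong to $L^2_{loc}(B)$.

\textit{Step 3. Regularity in $\eta$.} The identity $\pa_\eta^2\pa_\xi^kw=\pa_\eta\pa_\xi^k(Pf)-\eta\pa_\xi^{k+1}f$ gives $\pa_\eta\pa_\xi^kw\in L^2_{loc}$ for every $k$. So all $\pa_\xi^kw$ are continuous, and then so are all $\pa_\xi^kf$. The same identity now gains one derivative in $\eta$ at a time.
\end{proof}

\section{Invariant sets \eqref{inv1} and \eqref{inv2}}
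\subsection{Proof of Theorem \ref{T1}}
\begin{proof}
Let $G$ be a Lipschitz extension of $1/w_\Gamma$ to $\overline D$. Put
\[
V=\{\phi\in H^1(D):\phi=0\text{ on }\eta=\eta_\pm\},\qquad a(r)=\big(\min\{\max\{r,K^{-1}\},K\}\big)^{-2}.
\]

\textit{Step 1. Elliptic regularization.} For $0<\ve<1$ we look for $f\in G+V$ such that, for all $\phi\in V$,
\begin{equation}\label{reg}
\iint_D\big[\ve\pa_\xi f\pa_\xi\phi+a(f)\pa_\eta f\pa_\eta\phi+(\eta\pa_\xi f-P\pa_\eta f)\phi\big]+\int_\Sigma|\eta|(f-G)\phi\,d\eta=0.
\end{equation}
For $\phi\in V$ we have
\begin{equation}\label{pos}
\iint_D(\eta\pa_\xi\phi-P\pa_\eta\phi)\phi+\int_\Sigma|\eta|\phi^2\,d\eta=\frac12\int_{\{\xi=0\}\cup\{\xi=L\}}|\eta|\phi^2\,d\eta\ge0.
\end{equation}
So if $a(f)$ is replaced by $a(\bar f)$ with $\bar f\in L^2(D)$, the Lax--Milgram theorem gives a unique solution, bounded in $H^1$ independently of $\bar f$. The map $\bar f\mapsto f$ is continuous and compact on $L^2(D)$, and Schauder's theorem gives a solution $f^\ve$ of \eqref{reg}.

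Take $\phi=(f^\ve-K)_+$ and $\phi=-(K^{-1}-f^\ve)_+$. In both cases $(f^\ve-G)\phi\ge\phi^2$ on $\Sigma$, so \eqref{pos} forces $\phi=0$. Then take $\phi=f^\ve-G$. We obtain, uniformly in $\ve$,
\begin{equation}\label{en}
K^{-1}\le f^\ve\le K,\qquad\ve\|\pa_\xi f^\ve\|_{L^2}^2+\|\pa_\eta f^\ve\|_{L^2}^2\le C.
\end{equation}

\textit{Step 2. The limit $\ve\to0$.} The functions $F^\ve=\eta f^\ve-\ve\pa_\xi f^\ve$ are bounded in $L^2(D)$, and $\pa_\xi F^\ve=\pa_\eta(a(f^\ve)\pa_\eta f^\ve+Pf^\ve)$ is bounded in $L^2_\xi H^{-1}_\eta$. By the Aubin--Lions lemma, $F^\ve$ has a subsequence that converges in $L^2_\xi H^{-1}_\eta$. By \eqref{en}, $\eta f^\ve$ converges there too, and it is bounded in $L^2_\xi H^1_\eta$. Hence it converges in $L^2(D)$, and we may assume $f^\ve\to f$ almost everywhere. The limit satisfies $K^{-1}\le f\le K$, $f-G\in L^2(0,L;H^1_0)$ and
\[
\iint_D\big[f^{-2}\pa_\eta f\pa_\eta\phi-\eta f\pa_\xi\phi-P\phi\,\pa_\eta f\big]=\int_\Sigma|\eta|G\phi\,d\eta
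\]
for all $\phi\in C^1(\overline D)$ that vanish on $\pa D\setminus\Sigma$.

By Lemma \ref{L21}, $w=1/f$ is smooth in $D$. In $\eta>0$, and after the rotation \eqref{rot} in $\eta<0$, the last identity is the weak form of a parabolic problem with Lipschitz data. By (A), $w$ is continuous on $\overline D\setminus\{(0,0),(L,0)\}$ and equals $w_\Gamma$ on $\Gamma$.

\textit{Step 3. Proof of \eqref{L1}.} Let $w,\tilde w$ be two solutions with values in $[K^{-1},K]$, and put $e=|f-\tilde f|$. The differences $f-\tilde f$ and $w-\tilde w$ have opposite signs. So \eqref{feq} and Kato's inequality give, in distributions,
\begin{equation}\label{kato}
\eta\pa_\xi e-P\pa_\eta e\le\pa_\eta^2|w-\tilde w|,\qquad |w-\tilde w|=w\tilde w\,e.
\end{equation}
Consider the concave weight
\[
\chi(\eta)=\cosh\Big(\mu\frac{\eta_+-\eta_-}2\Big)-\cosh\Big(\mu\Big(\eta-\frac{\eta_++\eta_-}2\Big)\Big),
\]
where $\mu>0$ satisfies $K^{-2}\mu^2-\mu\sup|P|\ge1$. Then $\chi(\eta_\pm)=0$ and $P\chi'-w\tilde w\chi''\ge1$. Test \eqref{kato} with $(\chi-\ve)_+$ and let $\ve\to0$. This gives
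\[
\frac d{d\xi}\int\eta\chi e\,d\eta+\int e\,d\eta\le\sum_\pm|\chi'(\eta_\pm)|\,|w-\tilde w|(\xi,\eta_\pm).
\]
Integrate over $(0,L)$. The end terms converge by dominated convergence, and their parts outside $\Sigma$ are nonnegative terms on the left. This proves \eqref{L1}. Since $K$ can be enlarged, it also proves uniqueness among all solutions.
\end{proof}

\subsection{The outer regions}
From now on $L\le1$, except in Section \ref{long}. Constants depend on $u_0,u_1,U$ but not on $L$. In view of \eqref{rot}, set
\[
u^+(y)=u_0(y),\quad u^-(y)=-u_1(H-y),\quad P^+(x)=p'(x),\quad P^-(x)=-p'(L-x).
\]
Let $q^+=+\infty$ and $q^-=\int_0^H|u_1|\,dy$. Define $W_0^\pm$ on $[0,q^\pm)$ by $W_0^\pm(\int_0^yu^\pm)=u^\pm(y)^2$.

By \eqref{data} we can fix $\delta>0$ and $K\geq2$ such that each $u^\pm$ increases from $0$ to $5\delta$ with
\begin{equation}\label{K}
2K^{-1}\le(u^\pm)'\le K/2.
\end{equation}
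On this initial interval define $w_0^\pm$ by $w_0^\pm(u^\pm)=(u^\pm)'$. For $j=2,\dots,5$ let $\psi_j^\pm$ be the value of $\int_0^yu^\pm$ at the point of this interval where $u^\pm=j\delta$. We omit the sign when a statement applies to both sides, and we write $\rho=\min\{1,q-\psi\}$.

\begin{proposition}\label{P31}
For each $A>0$ there are $L_A,C>0$ with the following property. Let $L\le L_A$, and let $\|\gamma\|_{C^2([0,L])}\le A$ with
\begin{equation}\label{comp}
\gamma(0)=W_0(\psi_2),\qquad\gamma'(0)=\big(\sqrt{W_0}\,W_0''\big)(\psi_2)-2P(0).
\end{equation}
Then \eqref{VM} has a classical solution on $[0,L]\times[\psi_2,q)$, smooth for $\psi>\psi_2$, such that $W(0,\cdot)=W_0$, $W(\cdot,\psi_2)=\gamma$ and
\begin{equation}\label{inv3}
C^{-1}\rho\le W\le C\rho,\qquad|\pa_xW|\le C,\qquad x|\pa_xW|\le C\rho.
\end{equation}
If $q=+\infty$, then $W-U^2$ and $\pa_\psi W$ tend to zero uniformly as $\psi\to+\infty$.

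Moreover, let $\tilde W$ be continuous on the same set and a classical solution in its interior, with initial value $W_0$, lateral value $\tilde\gamma$, and $\tilde C^{-1}\rho\le\tilde W\le\tilde C\rho$. Then
\begin{equation}\label{stab}
\sup|W-\tilde W|\le C(A,\tilde C)\sup|\gamma-\tilde\gamma|.
\end{equation}
\end{proposition}

\begin{proof}
The function $z_0=\sqrt{W_0}W_0''-2P(0)=2(u^\pm)''-2P(0)$ is bounded, and $W_0$ is comparable to $\rho$ on $[\psi_2,q)$. Put $q_\ve=q-\ve$ if $q$ is finite, and $q_\ve=1/\ve$ otherwise. We first solve on $(\psi_2,q_\ve)$, with the compatible condition
\begin{equation}\label{bc}
W(x,q_\ve)=W_0(q_\ve)+z_0(q_\ve)\,\ve^2\big(1-e^{-x/\ve^2}\big).
\end{equation}
For small $L$ and $\ve$, the boundary values lie between $W_0/2$ and $2W_0$. All estimates below are uniform in $\ve$.

\textit{Step 1. Bounds for $W$.} If $q=+\infty$, they follow for small $L$ from the maximum principle for $W+2\int_0^xP$. If $q$ is finite, let $s=q-\psi\in[\ve,\ell]$, where $\ell=q-\psi_2$, and set
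\[
\underline W=c(s+s^{5/4})-Nxs,\qquad\overline W=N(2\ell^{1/4}s-s^{5/4}).
\]
Choose $c$ small, then $N$ large, and then $L\le c/(2N)$. We get $cs/2\le\underline W<W_0/2$, $\overline W>2W_0$ and
\begin{align*}
\pa_x\underline W-\sqrt{\underline W}\,\pa_s^2\underline W+2P&\le-Ns-\tfrac15c^{3/2}s^{-1/4}+2P<0,\\
\pa_x\overline W-\sqrt{\overline W}\,\pa_s^2\overline W+2P&\ge\tfrac5{16}N^{3/2}\ell^{1/8}s^{-1/4}+2P>0.
\end{align*}
Hence $\underline W\le W\le\overline W$. In both cases (C) now provides the solution. By (A) and (C), $z=\pa_xW$ is bounded at any fixed distance from $q_\ve$. It remains to estimate $z$ near the wall when $q$ is finite.

\textit{Step 2. The bound $|z|\le C$.} Let $Z=1+\sup|z_0|$. We claim that, for a small $s_0\le1$ and then small $L$,
\begin{equation}\label{zinv}
|z|<Z(1+s^{1/4})\quad\text{for }\ve\le s\le s_0.
\end{equation}
Suppose that equality first occurs at a point with $x>0$ and $\ve<s<s_0$. There $|z|\le2Z$, so the potential in \eqref{zeq} is at most $C/s$ in absolute value. With $\pm$ the sign of $z$ at that point, the concavity of $s^{1/4}$ and Step 1 give
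\[
0\le\pm\pa_xz\le-c's^{-5/4}+Cs^{-1}.
\]
Fix $s_0$ so small that the right side is negative for $s\le s_0$; then no such point exists. The inequality \eqref{zinv} holds on $x=0$, and on $s=\ve$ by \eqref{bc}. On $s=s_0$, (A) gives $|z-z_0|\le CL<1$ for small $L$. This proves the claim.

\textit{Step 3. The bound $x|z|\le Cs$.} By Step 2, $\zeta=xz$ satisfies
\[
|\pa_x\zeta-\sqrt W\pa_s^2\zeta|\le C_1s^{-1}|\zeta|+C_1.
\]
The weight $\chi=2s-s^{5/4}$ satisfies $-\sqrt W\chi''-C_1s^{-1}\chi\ge c's^{-1/4}-2C_1\ge1$ for $s\le s_1$, if $s_1$ is small. We have $\zeta=0$ on $x=0$, $|\zeta|\le Z\ve^2$ on $s=\ve$, and $|\zeta|\le C$ on $s=s_1$. So for a large $C_2>C_1$, $|\zeta|$ can never reach $C_2\chi$ in $\ve\le s\le s_1$.

\textit{Step 4. The limit.} By (A) and (C), a subsequence converges as $\ve\to0$ to a solution that satisfies \eqref{inv3}. By \eqref{VM},
\begin{equation}\label{W2}
|\pa_\psi^2W|\le C\rho^{-1/2}.
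\end{equation}
If $q=+\infty$, then $W-U^2$ is a bounded solution of $\pa_x\phi=\sqrt W\pa_\psi^2\phi$ whose initial value tends to zero. Comparison gives $|W-U^2|\le\nu+C_\nu e^{Cx-\psi}$ for every $\nu>0$. Interpolation with \eqref{W2} then shows that $\pa_\psi W\to0$.

\textit{Step 5. Proof of \eqref{stab}.} The difference $d=W-\tilde W$ solves
\[
\pa_xd=\sqrt{\tilde W}\,\pa_\psi^2d+\kappa d,\qquad\kappa=\frac{\pa_\psi^2W}{\sqrt W+\sqrt{\tilde W}},\qquad|\kappa|\le\frac C\rho.
\]
If $q=+\infty$, the maximum principle for bounded solutions applies. Otherwise $e=d/s^{1/2}$ tends to zero uniformly at the wall and solves
\[
\pa_xe=\sqrt{\tilde W}\Big(\pa_s^2e+\frac1s\pa_se\Big)+\Big(\kappa-\frac{\sqrt{\tilde W}}{4s^2}\Big)e.
\]
The last coefficient is at most $Cs^{-1}-c's^{-3/2}$, which is bounded above. The maximum principle for $e$ gives \eqref{stab}.
\end{proof}

\section{Existence and uniqueness}
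We now prove Theorem \ref{T2}.

\subsection{Existence}
Let $\mathcal G$ be the set of pairs $g=(g^+,g^-)$ of Lipschitz functions from $[0,L]$ to $[K^{-1},K]$ with $g^\pm(0)=w_0^\pm(4\delta)$. We use the supremum norm on $\mathcal G$. For $g\in\mathcal G$, let $w$ be given by Theorem \ref{T1} with $\eta_\pm=\pm4\delta$ and the data
\[
w^\pm(0,\eta)=w_0^\pm(\eta)\quad(0<\eta<4\delta),\qquad w^\pm(\xi,4\delta)=g^\pm(\xi).
\]
Here $w^+=w$ and $w^-(\xi,\eta)=w(L-\xi,-\eta)$. The function $w^\pm$ solves the Crocco equation with pressure gradient $P^\pm$.

\textit{Step 1. A contraction.} We work on either side and omit the sign. By \eqref{inv1} and (A), all derivatives of $w$ are bounded on $[0,L]\times[\delta,3\delta]$, uniformly in $g$. So for small $L$ the problem
\begin{equation}\label{ode}
aa'=(w\pa_\eta w)(x,a)-P,\qquad a(0)=2\delta,
\end{equation}
has a solution $a:[0,L]\to(\delta,3\delta)$. By \eqref{rec}, $\eta=a(\xi)$ is a streamline. The function $\gamma=a^2$ is bounded in $C^2$ uniformly in $g$. It satisfies \eqref{comp}, because $2w_0w_0'$ and $\sqrt{W_0}W_0''$ both equal $2(u^\pm)''$.

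Let $W$ be given by Proposition \ref{P31}. Interpolation between \eqref{inv3} and \eqref{W2} gives
\[
|W-W_0|+|\pa_\psi W-W_0'|\le CL^{1/2}\quad\text{on }[0,L]\times[\psi_2,\psi_5].
\]
By \eqref{K}, for small $L$ we have $K^{-1}\le\frac12\pa_\psi W\le K$ on this set, and $W(x,\theta(x))=16\delta^2$ for a unique $\theta(x)\in(\psi_3,\psi_5)$. Define
\[
(\mathcal Tg)^\pm(x)=\tfrac12\pa_\psi W^\pm(x,\theta^\pm(x)).
\]
Then $\mathcal Tg\in\mathcal G$. By (A), its Lipschitz constant is at most a number $N$ that does not depend on $g$.

Let $\tilde g\in\mathcal G$ be a second pair. By \eqref{L1} and (B),
\[
\|w-\tilde w\|_{C^1([0,L]\times[\delta,3\delta])}\le C\|w-\tilde w\|_{L^1(D)}\le CL\|g-\tilde g\|.
\]
Gronwall's inequality for \eqref{ode} gives the same bound for $\sup|\gamma-\tilde\gamma|$. By \eqref{stab} and (B), it also holds for $W-\tilde W$ in $C^1([0,L]\times[\psi_3,\psi_5])$, and hence for $\sup|\theta-\tilde\theta|$. Thus, for small $L$,
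\begin{equation}\label{contr}
\|\mathcal Tg-\mathcal T\tilde g\|\le CL\|g-\tilde g\|\le\tfrac12\|g-\tilde g\|.
\end{equation}
The elements of $\mathcal G$ with Lipschitz constant at most $N$ form a complete metric space. Therefore $\mathcal T$ has a fixed point $g$, and by \eqref{contr} it is the only one in $\mathcal G$.

\textit{Step 2. The solutions agree on the overlaps.} Let $g$ be the fixed point. On either side consider
\[
R=\{0\le\xi\le L,\ a(\xi)\le\eta\le4\delta\}.
\]
Define $\psi_M\in[\psi_2,\theta(\xi)]$ by $W(\xi,\psi_M)=\eta^2$. Let $\psi_C$ be the stream function of $w$ given by \eqref{rec}, with $\psi_C(0,2\delta)=\psi_2$. Eliminating $w$ from \eqref{rec}, we see that both functions solve
\[
\pa_\xi\psi=\frac{\eta}{(\pa_\eta\psi)^2}\pa_\eta^2\psi-\frac1{\pa_\eta\psi}+\frac P\eta\pa_\eta\psi.
\]
They agree on $\xi=0$. Both equal $\psi_2$ on $\eta=a(\xi)$, by \eqref{ode} and $\gamma=a^2$. Both have $\pa_\eta\psi=4\delta/g$ on $\eta=4\delta$, since $\mathcal Tg=g$.

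The derivatives $\pa_\eta\psi_M$ and $\pa_\eta\psi_C$ are continuous and positive on $R$, and $\pa_\eta^2\psi_M$ is bounded. So $d=\psi_C-\psi_M$ solves
\[
\pa_\xi d=\eta(\pa_\eta\psi_C)^{-2}\pa_\eta^2d+b\,\pa_\eta d
\]
with $b$ bounded. Comparison with $\pm\ve e^{\eta+C\xi}$ gives $d=0$.

\textit{Step 3. Return to the physical variables.} We build the solution upward from the wall in three pieces:
\begin{equation}\label{glue}
\begin{aligned}
u&=-\sqrt{W^-(L-x,\psi)}&&\text{at }y=Y_1(x,\psi)=\int_\psi^{q^-}\frac{d\psi'}{\sqrt{W^-(L-x,\psi')}},\\
u&=\eta&&\text{at }y=Y_2(x,\eta)=Y_1(x,\theta^-(L-x))+\int_{-4\delta}^\eta\frac{d\eta'}{w(x,\eta')},\\
u&=\sqrt{W^+(x,\psi)}&&\text{at }y=Y_3(x,\psi)=Y_2(x,4\delta)+\int_{\theta^+(x)}^\psi\frac{d\psi'}{\sqrt{W^+(x,\psi')}}.
\end{aligned}
\end{equation}
The $Y_j$ are continuous up to $x=0$ and $x=L$ by dominated convergence. By \eqref{inv3}, $Y_1$ is $C^1$ in $x$ for $x<L$, and
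\begin{equation}\label{Yx}
|\pa_xY_1|\le C(L-x)^{-1}(q^--\psi)^{1/2}.
\end{equation}
So in the interior each $Y_j$ is a smooth function plus the same $C^1$ function $Y_1(x,\theta^-(L-x))$. By Step 2, neighbouring pieces have the same $u$, and the same stream function up to a constant, on an open overlap. Hence they form one solution of the differential equations, with the interior regularity in (S3).

Near the wall $v=u\pa_xY_1$, which tends to zero by \eqref{Yx}. By \eqref{W2}, $\pa_yu=\frac12\pa_\psi W^-$ is continuous up to the wall, and by \eqref{inv3} it is negative there. Put $\Lambda=Y_2(\cdot,0)$. The rest of (S1)--(S2), and the additional properties in Theorem \ref{T2}(i), follow from Theorem \ref{T1} and Proposition \ref{P31}. \qed

\subsection{Uniqueness}
In this subsection $(u,v)$ is any reversed solution. By the inflow boundary we mean the points with $x=0$, $u>0$ or with $x=L$, $u<0$.

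\begin{lemma}\label{L41}
Let $y_1,y_2\in C([0,L])$ with $0\le y_1<\Lambda<y_2$, and let $R=\{y_1(x)\le y\le y_2(x)\}$. Suppose that $\pa_yu<k$ on the graphs of $y_1,y_2$ and on the part of the inflow boundary in $R$. Then $\pa_yu\le k$ in $R$. The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
The vorticity $\omega=\pa_yu$ solves $u\pa_x\omega+v\pa_y\omega=\pa_y^2\omega$. The function $\beta=(\omega-k)_+^3$ vanishes near the two graphs, and
\[
\pa_x(u\beta)+\pa_y(v\beta-\pa_y\beta)=-6(\omega-k)_+(\pa_y\omega)^2.
\]
So $E(x)=\int_{y_1}^{y_2}u\beta\,dy$ is nonincreasing. It is continuous on $[0,L]$ by (S2). Since $\beta=0$ on the inflow boundary, $E(0)\le0\le E(L)$. Therefore the right side vanishes identically. Then $(\omega-k)_+^2$ is independent of $y$, and so it is zero. For the reversed inequalities use $(k-\omega)_+^3$.
\end{proof}

Taking $y_1=0$ and $y_2$ a large constant, we obtain
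\begin{equation}\label{M}
\pa_yu\le M:=1+\max\{\sup u_0',\,\sup u_1'\}.
\end{equation}
Pass to von Mises variables on each side of $y=\Lambda(x)$, using \eqref{rot} on the lower side. Let $m(x)$ be the value of $\psi$ on this curve, and normalize $\psi$ on each side so that $m(0)=0$. Then $W(0,\cdot)=W_0$, and $W$ is a positive solution of \eqref{VM} for $m(x)<\psi<q$. We extend $W$ continuously by zero to $\psi\le m(x)$. By \eqref{M},
\begin{equation}\label{slope}
W(x,\psi)\le2M(\psi-m(x))_+.
\end{equation}

\begin{lemma}\label{L42}
Let $J\subset(0,q)$ be a compact interval. There are $L_J,C_J>0$, depending only on $J,u_0,u_1,U$, such that $C_J^{-1}\le W\le C_J$ on $[0,L]\times J$ whenever $L\le L_J$.
\end{lemma}

\begin{proof}
The upper bound is the maximum principle for $W+2\int_0^xP$ in $\{m(x)<\psi<q\}$.

For the lower bound, choose $r>0$ so small that the closed $r$-neighbourhood of $J$ lies in $(0,q)$ and $W_0>4Mr$ on it. For $\psi_*\in J$ put
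\[
B=\frac{4M}r\big(r^2-(\psi-\psi_*)^2\big)-Nx,\qquad N=1+\frac{8M}r\sqrt{4Mr}+2\sup_{[0,1]}|p'|,
\]
and assume $NL\le2Mr$. For each $x$, the set $\{B>0\}$ is an interval of half-length at least $r/\sqrt2$. At its left end $\pa_\psi B\ge8M/\sqrt2>2M$.

We have $W>B$ on $\{B\ge0\}$ when $x=0$. Suppose that there is a first $x<L$ for which $W=B$ at a point of this set. If the common value is positive, then at that point
\[
-N\ge\pa_xW=\sqrt W\pa_\psi^2W-2P\ge-\frac{8M}r\sqrt{4Mr}-2P,
\]
which is false. If the common value is zero, the point lies in $\psi\le m(x)$. Since $W\ge B>0$ inside the interval, the point is its left end and equals $m(x)$. Then $W\ge B$ contradicts \eqref{slope}. Hence $W(x,\psi_*)\ge B(x,\psi_*)\ge2Mr$ for all $x\in[0,L]$.
\end{proof}

\begin{proof}[Proof of uniqueness]
On each side apply Lemma \ref{L42} to an interval $J$ that contains $[\psi_2,\psi_5]$ in its interior. By (A), $W$ is smooth on $[0,L]\times[\psi_2,\psi_5]$, and there
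\[
|W-W_0|+|\pa_\psi W-W_0'|\le CL,
\]
with $C$ depending only on the data. Let $L$ be small in terms of the data. Then the streamlines $\psi=\psi_5^\pm$ are graphs over $[0,L]$, on which $|u|>4\delta$ and, by \eqref{K}, $K^{-1}<\pa_yu<K$. Lemma \ref{L41} and \eqref{K} give
\[
K^{-1}\le\pa_yu\le K\quad\text{between these two streamlines}.
\]

The Crocco transform $w$ is therefore defined for $|\eta|\le4\delta$, and it is a solution of \eqref{C}. Its traces $g^\pm$ on $\eta=\pm4\delta$ are the values of $\frac12\pa_\psi W^\pm$ at the point of $(\psi_3^\pm,\psi_5^\pm)$ where $W^\pm=16\delta^2$. They are smooth on $[0,L]$, so $g\in\mathcal G$. By Theorem \ref{T1}, $w$ is the function attached to $g$ in the existence proof.

Next, $a=\sqrt{W(\cdot,\psi_2)}$ takes values in $(\delta,3\delta)$ and solves \eqref{ode}, because $\frac12\pa_xW=w\pa_\eta w-P$. By (S1) and (S2), $W$ is comparable to $\rho$ for $\psi\ge\psi_2$. So \eqref{stab}, with $\tilde\gamma=\gamma$, shows that $W$ is the solution given by Proposition \ref{P31}.

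Thus $\mathcal Tg=g$. By \eqref{contr}, the pair $g$ is determined by the data, and so are $w$ and $W^\pm$. Finally $u$ is given by \eqref{glue}, and $v$ is determined by $u$.
\end{proof}

\subsection{Nonexistence on long plates}\label{long}
\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Let $U\equiv1$, and let $(u,v)$ be a reversed solution on a plate of length $L$. Put
\[
\tau(x)=\pa_yu(x,0)<0,\qquad I(x)=\int_{\{u<1/2\}}(\pa_yu)^2\,dy.
\]
Let $\phi\in C^{1,1}_{loc}(\R)$ vanish on $[\frac12,+\infty)$. Then $\phi(u)=0$ for large $y$. Multiplying \eqref{P} by $\phi'(u)$ and integrating gives
\begin{equation}\label{id}
\frac d{dx}\int_0^\infty u\phi(u)\,dy=-\phi'(0)\tau-\int_0^\infty\phi''(u)(\pa_yu)^2\,dy.
\end{equation}
Let $\beta(r)=(\frac12-r)_+^2$ and
\begin{gather*}
A=\int_0^\infty u_0\beta(u_0)\,dy+\int_0^H|u_1|\beta(u_1)\,dy,\qquad B=\int_0^Hu_1^2\beta(u_1)\,dy,\\
Q=\int_H^\infty\big(u\beta(u)\big)(L,y)\,dy\ge0.
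\end{gather*}
For $\phi=\beta$, the right side of \eqref{id} is $\tau-2I\le-2I$. Integrating over $(0,L)$ and using (S1), we get
\[
Q+2\int_0^LI\,dx\le A.
\]
For $\phi(r)=r\beta(r)$ we have $\phi'(0)=\frac14$, and $\phi''=6r-2\le1$ when $r<\frac12$. So $J(x)=\int_0^\infty u^2\beta(u)\,dy$ satisfies $J'\ge-I$. Hence
\[
J(x)\le J(L)+\int_0^LI\,dx\le B+\frac Q2+\int_0^LI\,dx\le B+\frac A2.
\]
On the other hand, $u(x,\cdot)$ passes from $0$ to $\frac12$, so the Cauchy--Schwarz inequality gives
\[
\frac1{48}=\int_0^{1/2}r\Big(\frac12-r\Big)dr\le\int_0^\infty|u|\Big(\frac12-u\Big)_+|\pa_yu|\,dy\le\sqrt{J(x)I(x)}.
\]
Squaring and integrating in $x$, we conclude that $L\le576\,A(A+2B)=:L_1$.
\end{proof}

\end{document}
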